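# Balanced hyperplane arrangements and Hirzebruch's property in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Panov and Petrunin found a condition in codimension two that is necessary for the ramification of a complex hyperplane arrangement to be CAT[0], and conjectured that it is sufficient. We call the arrangements satisfying it *balanced*.

We classify the irreducible balanced arrangements in $\mathbb C^n$ for $n\ge 10$, and the real ones for $n\ge 9$. They are weighted versions of the braid and monomial arrangements. The example of $E_8$ shows that the bound in the real case is optimal.

In these dimensions we deduce that balanced arrangements have aspherical complements. We also classify Dunkl systems with positive weights, Euclidean $\vee$-systems, and the arrangements that are singular loci of non-negatively curved polyhedral Kähler metrics on projective space. Finally, we answer Hirzebruch's question for stable arrangements in $\mathbb{CP}^m$ with $m\ge 9$.

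## 1. Introduction

Let $\mathcal H$ be a finite arrangement of linear hyperplanes in a Hermitian space $V$ of dimension $n$. Its *ramification* $\operatorname{Ram}_{\mathcal H}V$ is the metric completion of the universal cover of its complement. Panov and Petrunin [PP1] ask two things about arrangements. The first is which of them have CAT[0] ramification. The second, following Hirzebruch, is whether the numerical constraints behind polyhedral Kähler metrics force an arrangement to come from a reflection group. Both questions lead to the same class of arrangements, and in this paper we determine that class in high dimensions.

**Balanced arrangements.** The normal lines to the hyperplanes of $\mathcal H$ will be called *roots*. A vector spanning a root will also be called a root.

We say that $\mathcal H$ is *balanced* if the following holds for every two-dimensional subspace $L$ containing at least two roots: each nonzero vector of $L$ makes an angle at most $\frac\pi4$ with some root in $L$.

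It is shown in [PP1] that $\mathcal H$ is balanced whenever $\operatorname{Ram}_{\mathcal H}V$ is CAT[0]. The converse is the last conjecture in Section 2 of that paper. All complex reflection arrangements are balanced, but the definition involves no symmetry.

An arrangement is *irreducible* if its roots span $V$ and cannot be divided into two non-empty mutually orthogonal sets. Every arrangement is an orthogonal product of irreducible ones and an empty one. An arrangement is *real* if its roots are spanned by vectors with real inner products.

An arrangement is *classical* if it is isometric to one of the following. In both cases the Hermitian form is $\sum w_i|x_i|^2$, and $e_i$ are the standard basis vectors.

* *Braid type.* Here $V=\{x\in\mathbb C^{n+1}:\sum x_i=0\}$, the weights $w_0,\dots,w_n$ are non-negative, and at most one of them is zero. The roots are all $e_i-e_j$.
* *Monomial type.* Here $V=\mathbb C^n$ and all $w_i$ are positive. We are given an integer $r\ge2$ and a set $J\subset\{1,\dots,n\}$ containing every $i$ for which $w_i$ is not maximal. The roots are all $e_i-\zeta e_j$ with $i\ne j$ and $\zeta^r=1$, together with $e_i$ for $i\in J$.

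**1.1. Theorem.** *Let $\mathcal H$ be an irreducible arrangement in a Hermitian space of dimension $n$. Assume that $n\ge10$, or that $\mathcal H$ is real and $n\ge9$. Then $\mathcal H$ is balanced if and only if it is classical.*

The arrangement of $E_8$ is real, irreducible and balanced, but not classical. So the second bound is optimal, and the first exceeds the optimal one by at most one.

The theorem is an analogue of the classifications of Coxeter and Shephard–Todd with the group removed. The closest earlier result known to us is the computer-assisted classification of crystallographic arrangements by Cuntz and Heckenberger [CH]. There too only classical series survive above rank eight, but the roots are subject to an integrality condition. We know of no earlier classification of balanced arrangements, or of the Dunkl systems discussed below, in any dimension $n\ge3$.

**1.2. Corollary.** *Let $\mathcal H$ and $n$ be as in the theorem.*

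*(a) If $\operatorname{Ram}_{\mathcal H}V$ is CAT[0], then $\mathcal H$ is classical.*

*(b) If $\mathcal H$ is balanced, then it is linearly isomorphic to a restriction of a reflection arrangement, it is free, and its complement is aspherical.*

Asphericity in (b) is the topological conclusion that the conjecture in [PP1] was designed to give. We do not prove the CAT[0] inequality itself. For irreducible arrangements in these dimensions, the theorem reduces the conjecture to the two explicit families above. For positive weights, the first family gives the braid spaces with masses studied in [PP2].

**Dunkl systems.** Denote by $P_p$ the orthogonal projection to a root $p$, and assign a weight $a_p>0$ to each root. Couwenberg, Heckman and Looijenga [CHL] call this data a *Dunkl system* if, for each two-dimensional subspace $L$, the operator $\sum_{p\subset L}a_pP_p$ commutes with every $P_p$, $p\subset L$. These systems are the input of their construction of complex hyperbolic structures. The real ones are the Euclidean $\vee$-systems of Veselov [V], whose classification is a long-standing problem; see [FV] and [BPV].

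**1.3. Corollary.** *An irreducible Dunkl system with positive weights is classical if $n\ge10$, or if it is real and $n\ge9$. Moreover, all $w_i$ are positive, and for some constants $\lambda>0$ and $t$ we have*
$$a_{e_i-\zeta e_j}=\lambda\Big(\frac1{w_i}+\frac1{w_j}\Big),\qquad a_{e_i}=\frac{\lambda r}{w_i}+t .$$
*In the monomial case the last expression vanishes for $i\notin J$.*

In particular, the irreducible Euclidean $\vee$-systems of rank at least $9$ are the two classical series of Chalykh and Veselov [CV]. They are all free, which answers a question from [FV] for these systems.

**Polyhedral metrics and Hirzebruch's question.** An arrangement of $N$ hyperplanes in $\mathbb{CP}^{n-1}$ has *Hirzebruch's property* if each hyperplane meets the others along exactly $(1-\frac2n)N+1$ subspaces of codimension two. For $n=3$ this is the property discussed in [PP1]; the real line arrangements with this property were classified by Panov [P]. The arrangement is *stable* if every non-empty subspace of codimension $k\ge1$ lies in fewer than $kN/n$ of its hyperplanes.

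**1.4. Corollary.** *Let $\mathcal H$ be a hyperplane arrangement in $\mathbb{CP}^{n-1}$, with $n\ge10$.*

*(a) If $\mathcal H$ is the singular locus of a non-negatively curved polyhedral Kähler metric, then it is projectively equivalent to a classical arrangement.*

*(b) If $\mathcal H$ is stable and has Hirzebruch's property, then it is projectively equivalent to the reflection arrangement of $S_{n+1}$, $G(r,r,n)$ or $G(r,1,n)$.*

The passage from these hypotheses to Dunkl systems is due to de Borbon and Panov [BP1, BP2].

**About the proof.** There are three steps.

First, consider mutually orthogonal roots whose span contains no other roots. We show that any root is non-orthogonal to at most three of them (Lemma 4.1). This plays the role of the exclusion of the diagram $\widetilde D_4$ in Coxeter's classification. As there are no reflections, it is proved by an extremal argument.

Second, we show that the whole arrangement is classical as soon as one configuration of three orthogonal pieces has no root that is non-orthogonal to all three (Proposition 5.1).

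Third, we produce such a configuration using Kelly's complex version of the Sylvester–Gallai theorem. This is the only place where a large dimension is needed, and it is the only outside result used in the proof of Theorem 1.1. Applying Sylvester–Gallai theorems to quotients in order to split off a point is a known device in matroid theory; see [GK].

## 2. More questions and observations

**Balanced arrangements need not carry Dunkl weights.** Let $u_1,\dots,u_k$ be the vertices of a regular polygon inscribed in the unit circle, and fix $0<t\le1$. Take the roots $(tu_i,1)$ and $(u_i-u_j,0)$ in $\mathbb C^3$. Apart from the horizontal plane, a plane spanned by roots contains either an orthogonal pair or the three sides of an isosceles triangle with apex angle $\psi\le\frac\pi2$. So the arrangement is balanced.

The Dunkl condition would give all $(tu_i,1)$ the same weight $a$, and would give the base of each such triangle the weight $2a\cos\psi$. For $k\ge5$ there are parallel chords of different lengths, so no positive weights exist. For this reason we work without weights.

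**The metric condition is needed.** In a balanced arrangement, any two non-orthogonal roots are coplanar with a third one. This property alone does not imply the theorem. To see this, add the roots $e_i-\frac1{n+1}\sum_j e_j$ to the standard braid arrangement. The property persists, but for $n\ge 6$ the result is not classical.

**Dimension nine.** We expect Theorem 1.1 to hold for complex arrangements with $n=9$ as well. The proof shows that a counterexample would restrict, on some three-dimensional intersection of its hyperplanes, to a line arrangement without double points.

## 3. Preliminaries

Throughout Sections 3–5 the arrangement is balanced and $\Phi$ is its set of roots. Inner products are linear in the first argument.

A root is *linked* to a vector or to a subspace if it is not orthogonal to it. A *flat* is a subspace spanned by roots; the roots in a flat form a balanced arrangement. A flat is *irreducible* if this arrangement is. For example, a flat is irreducible if it is spanned by a set of roots that is connected under linking.

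**Moving a root.**

**3.1. Lemma.** *Let $p$ and $q$ be distinct linked roots. Then there is $\tau\ne0$ such that $p+\tau q$ is a root and*
$$\operatorname{Re}\frac{\langle p+\tau q,q\rangle}{\langle p,q\rangle}\le0 .$$

*Proof.* After rescaling, $p=y+t_0q$, where $y$ and $q$ are orthonormal and $t_0>0$. The roots in this plane other than $q$ have the form $y+tq$.

Suppose that $\operatorname{Re}t>0$ for all of them. Then $|1-t|^2<1+|t|^2$, so each of them makes an angle greater than $\frac\pi4$ with $y-q$. For small $\varepsilon>0$, the vector $y-(1-\varepsilon)q$ then makes an angle greater than $\frac\pi4$ with every root in the plane, including $q$. This is a contradiction. $\square$

We say that $p+\tau q$ is obtained by *moving $p$ along $q$*. In particular, two distinct linked roots $p,q$ always have a *third root* $\alpha p+\beta q$ with $\alpha\beta\ne0$.

**Linking two subspaces.**

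**3.2. Lemma.** *If $\Phi$ is irreducible, then it is not contained in a union of two proper subspaces. Consequently, for any two nonzero subspaces there is a root linked to both, and the roots linked to a given nonzero subspace span $V$.*

*Proof.* Suppose $\Phi\subset U_1\cup U_2$. The sets $\Phi_1=\Phi\setminus U_2$ and $\Phi_2=\Phi\setminus U_1$ are non-empty, since $\Phi$ spans $V$. A third root of $p_1\in\Phi_1$ and $p_2\in\Phi_2$ could lie in neither $U_1$ nor $U_2$. Hence $\Phi_1\perp\Phi_2$.

Suppose a root $q\subset U_1\cap U_2$ is linked to some $p_1\in\Phi_1$. Then their third root is in $\Phi_1$, so $q$ lies in the span of $\Phi_1$. Thus every root lies in this span or is orthogonal to it. Both cases occur, which contradicts irreducibility. $\square$

**Splitting off a root.** A line is *ordinary* for a finite set of points if it contains exactly two of them.

**3.3. Sylvester–Gallai and Kelly theorems.** *A finite set in a real projective space that is not contained in a line has an ordinary line. A finite set in a complex projective space that is not contained in a plane has an ordinary line* [K].

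**3.4. Lemma.** *Assume $\Phi$ spans $V$. Let $F$ be an irreducible flat of codimension at least $4$, or at least $3$ if $\Phi$ is real. Then there is a root $q\perp F$ such that $q$ is the only root in $F+q$ outside $F$.*

*Proof.* Apply 3.3 to the images of the roots in the projectivization of $V/F$. An ordinary line gives a flat $G\supset F$ with $\dim G=\dim F+2$, whose roots lie in two proper subspaces of $G$.

By Lemma 3.2, the roots in $G$ split into two non-empty orthogonal sets. One of them contains all the roots of $F$. Any root $q$ in the other has the required property. $\square$

**Recognizing classical arrangements.** The following is a standard argument for Dowling geometries; compare [KK].

**3.5. Lemma.** *Assume $\Phi$ is irreducible and $n\ge3$. Suppose that in some orthogonal basis $e_1,\dots,e_n$ every root has at most two nonzero coordinates. Then $\Phi$ is classical.*

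*Proof.* For $i\ne j$, let $G_{ij}$ be the set of $\zeta\ne0$ such that $e_i-\zeta e_j$ is a root. It is non-empty by Lemma 3.2. Rescale the basis so that all $e_1-e_j$ are roots.

For distinct $i,j,k$, the roots $e_i-\zeta e_j$ and $e_j-\eta e_k$ are linked. Their third root can only be $e_i-\zeta\eta e_k$. So $G_{ij}G_{jk}\subset G_{ik}$. It follows that all $G_{ij}$ contain $1$, coincide, and are closed under multiplication. Hence they equal the group of $r$-th roots of unity for some $r$. Set $w_i=|e_i|^2$.

Suppose $r=1$. Since $\Phi$ spans $V$, some $e_i$ is a root. Then each other $e_j$ is the third root of $e_i$ and $e_i-e_j$. This is braid type with $w_0=0$.

Suppose $r\ge2$ and $w_j<w_i$. Then $e_i$ and all $e_i-\zeta e_j$ make angles greater than $\frac\pi4$ with $e_j$, so $e_j$ is a root. This is monomial type. $\square$

## 4. At most three links

A set of mutually orthogonal roots is *elementary* if its span contains no other roots. Subsets of an elementary set are elementary.

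**4.1. Lemma.** *No root is linked to four members of an elementary set.*

*Proof.* Suppose a root is linked to all members of an elementary set $q_1,\dots,q_4$ of unit vectors. It does not lie in their span. So it has the form $d+\sum s_iq_i$, where $d\ne0$ is orthogonal to all $q_i$ and all $s_i$ are nonzero.

Fix $d$. Among all roots of this form with all $s_i\neq0$, choose one with maximal $\sum|s_i|^2$. Number the coordinates so that $|s_1|\le|s_2|\le|s_3|\le|s_4|$, and put
$$p(z_1,z_2)=d+z_1s_1q_1+z_2s_2q_2+s_3q_3+s_4q_4 .$$

Moving $p(1,1)$ along $q_1$ and along $q_2$ gives roots $p(\omega_1,1)$ and $p(1,\omega_2)$ with $\operatorname{Re}\omega_i\le0$. By maximality, $|\omega_i|\le1$.

Let $L$ be the plane spanned by these two roots, and let $u$ be their difference. The vector $u$ is a combination of $q_1$ and $q_2$ with both coefficients nonzero, so it is not a root. Hence every root in $L$ is of the form $p(z_1,z_2)$ with
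$$(1-\omega_2)z_1+(1-\omega_1)z_2=1-\omega_1\omega_2 .$$

We claim that every such root satisfies
$$|z_1s_1|^2+|z_2s_2|^2\le2|s_2|^2. \tag{1}$$
If $z_1z_2\ne0$, this follows from maximality. If $z_2=0$, then
$$|z_1|^2=\frac{|1-\omega_1\omega_2|^2}{|1-\omega_2|^2}\le\frac{(1+|\omega_2|)^2}{1+|\omega_2|^2}\le2,$$
which gives (1). In the same way, $z_1=0$ implies $|z_2|^2\le2$ and hence (1).

On the other hand,
$$|d|^2+|s_3|^2+|s_4|^2>2|s_2|^2 .$$
So every root in $L$ makes an angle greater than $\frac\pi4$ with the span of $q_1$ and $q_2$, and in particular with $u\in L$. This contradicts the balance condition. $\square$

## 5. One missing link determines the arrangement

**5.1. Proposition.** *Assume $\Phi$ is irreducible, and let $q,q'$ be two roots. Let $C$ be the span of a connected component, under linking, of the set of roots orthogonal to both $q$ and $q'$. Suppose that $\dim C\ge2$, and that there is a root $q_0\subset C$ such that no root is linked to all of $q_0$, $q$, $q'$. Then $\Phi$ is classical.*

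*Proof.* Note that $C$ is an irreducible flat. For a nonzero vector $d\perp C$, set
$$S(d)=\{z\in C:\ d+z\text{ is a root}\}.$$
Call $d$ *active* if $S(d)$ contains a nonzero point.

*Step 1. If $d$ is active, then every root in $C$ is parallel to the difference of two points of $S(d)$. In particular, $S(d)$ lies in no affine hyperplane of $C$.*

Let $R$ be the set of roots in $C$ that are linked to some point of $S(d)$. It is non-empty. By moving, each root in $R$ is parallel to a difference of two points of $S(d)$. A root in $C$ that is not in $R$ is orthogonal to $S(d)$, and hence to $R$. Since $C$ is irreducible, there is no such root.

*Step 2. Each active $d$ is non-orthogonal to exactly one of $q$ and $q'$.*

By Step 1, some root $d+z$ is linked to $q_0$. It cannot also be linked to both $q$ and $q'$. If it were linked to neither, it would belong to the component spanning $C$, which is impossible as $d\ne0$.

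So the active vectors are of two *kinds*. Both kinds occur, by Lemma 3.2 applied to $C$ and $q$, and to $C$ and $q'$. Step 2 also shows that a root linked to both $q$ and $q'$ is orthogonal to $C$.

*Step 3. The axes.*

Let $d,d'$ be active vectors of different kinds, and let $z\in S(d)$, $z'\in S(d')$. If $d+z$ and $d'+z'$ are linked, then their third root is linked to both $q$ and $q'$. It is therefore orthogonal to $C$, that is, $\alpha z+\beta z'=0$ with $\alpha\beta\ne0$. Thus, if $z$ and $z'$ are not both zero, then
$$z\text{ and }z'\text{ are nonzero and parallel,}\quad\text{or}\quad\langle z',z\rangle=-\langle d',d\rangle. \tag{2}$$

For fixed $z\ne0$, the equation in (2) defines an affine hyperplane $H_z\subset C$. By Step 1, $S(d')$ has a point outside $H_z$, and this point is a nonzero multiple of $z$.

It follows that the lines spanned by the nonzero points of $S(d)$ are the same for all active $d$. We call these lines the *axes*. They span $C$.

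We now consider two cases.

*Case 1: $\langle d',d\rangle=0$ for some active $d,d'$ of different kinds.*

By (2), distinct axes are orthogonal.

Let $d_1,d_2$ be any two non-orthogonal active vectors. Choose nonzero $z_1\in S(d_1)$ and $z_2\in S(d_2)$ on different axes. The roots $d_1+z_1$ and $d_2+z_2$ are linked. The projection of their third root to $C$ lies on no axis, so this root lies in $C$. Hence $d_1$ and $d_2$ are parallel.

Thus the axes, together with the lines spanned by active vectors, are mutually orthogonal. They span $V$, since the roots linked to $C$ do. Choose an orthogonal basis along these lines. Every root has at most two nonzero coordinates in it:

* For roots in $C$, this follows from Step 1.
* For roots $d+z$ with $d$ active, it is clear.
* A root $u\perp C$ is linked to some root $d+z$ with $d,z\ne0$, because the roots linked to $C$ span $V$. Moving gives a root $d+\tau u+z$. So $d+\tau u$ is active or zero, and $u$ lies in the span of two basis vectors.

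It remains to apply Lemma 3.5.

*Case 2: $\langle d',d\rangle\ne0$ for all active $d,d'$ of different kinds.*

Fix such a pair and set $\gamma=\langle d',d\rangle$. By (2), neither $S(d)$ nor $S(d')$ contains $0$. The hyperplane $H_z$ misses the origin, so it meets each axis at most once. It contains all points of $S(d')$ that are off the axis of $z$. Since there are at least two axes, $S(d')$ has exactly one point $z_i'$ on the $i$-th axis. Likewise $S(d)$ has exactly one point $z_i$ on it. By (2) and Step 1,
$$\langle z_k',z_i\rangle=-\gamma\quad\text{if and only if}\quad k\ne i. \tag{3}$$
So each point of $S(d')$ lies off an affine hyperplane containing all the others. Hence $S(d')$ is affinely independent, and there are exactly $\dim C+1\ge3$ axes.

Write $z_i'=\lambda_iz_i$. Comparing (3) for $(i,k)$ and $(k,i)$ gives $\gamma/\lambda_k=\overline{\gamma/\lambda_i}$ for $i\ne k$. As there are at least three indices, all the numbers $\gamma/\lambda_i$ are equal and real.

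Therefore all the sets $S(d)$, for $d$ active, are scalar multiples of one affinely independent set $\{\omega_i\}$. Let $D$ be the set of active $d$ with $S(d)=\{\omega_i\}$. Every active vector is a multiple of a unique element of $D$. By (3), there is a real number $\mu\ne0$ such that
$$\langle\omega_i,\omega_k\rangle=-\mu\ \ (i\ne k),\qquad w_i:=|\omega_i|^2+\mu\ne0,$$
and $\langle d,d'\rangle=\mu$ for all $d,d'\in D$ of different kinds.

We make four claims.

(i) *All $w_i$ are positive.*

The vector $\omega_i$ is linked to a root in $C$. Moving $d+\omega_i$ along this root gives some $d+\omega_k$, so the root is $\omega_i-\omega_k$. Its inner products with $d+\omega_i$ and $d+\omega_k$ are $w_i$ and $-w_k$. By Lemma 3.1, $w_k/w_i\ge0$. Since $w_i+w_k=|\omega_i-\omega_k|^2>0$, the claim follows.

(ii) *We have $\langle d_1,d_2\rangle=\mu$ for all distinct $d_1,d_2\in D$.*

We may assume that $d_1,d_2$ are of the same kind. Choose $d'\in D$ of the other kind. The claim says that $d_1+\omega_1$ and $d_2+\omega_2$ are orthogonal. Suppose not, and let
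$$\alpha(d_1+\omega_1)+\beta(d_2+\omega_2)$$
be their third root. Its projection to $C$ is nonzero. The vector $d_3=\alpha d_1+\beta d_2$ satisfies $\langle d_3,d'\rangle=(\alpha+\beta)\mu$.

If $d_3=0$, then $\alpha=-\beta$ and $d_1=d_2$, a contradiction. Otherwise $d_3$ is active and of the same kind as $d_1$. So the third root equals $\lambda(d+\omega_l)$ for some $d\in D$ of that kind and some $l$. Pairing with $d'$ gives $\lambda=\alpha+\beta$. Then $\alpha\omega_1+\beta\omega_2=(\alpha+\beta)\omega_l$, which contradicts affine independence.

(iii) *For $d\in D$, the number $w_d:=|d|^2-\mu$ is non-negative.*

Set $p=d+\omega_1$ and $p'=d+\omega_2$, so that $\langle p',p\rangle=w_d$. By affine independence, the only other possible root in their plane is $p'-p$. If $w_d<0$, then both $\langle p',p\rangle$ and $\langle p'-p,p\rangle$ are negative. This contradicts Lemma 3.1.

(iv) *Every root is the difference of two points of the set $X=\{\omega_i\}\cup\{-d:d\in D\}$.*

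For roots in $C$ this is Step 1, and for roots $d+\omega_i$ it is clear. A root $u\perp C$ is linked to some $d+\omega_i$, and moving gives a root $d+\tau u+\omega_i$.

If $d+\tau u=0$, then $\omega_i$ is a root. Moving $d+\omega_i$ along it would give a second point of $S(d)$ on the $i$-th axis, which is impossible. So $d+\tau u\in D$, and $u$ is parallel to a difference of two elements of $D$.

By (i)–(iii), each point of $X$ now carries a non-negative weight, namely $w_i$ or $w_d$. All inner products between points of $X$ are real, and the squared distance between two distinct points is the sum of their weights. In particular, at most one weight vanishes.

Consider the braid type space with these weights. The linear map sending $e_x-e_y$ to $x-y$, for $x,y\in X$, preserves the Hermitian form. By (iv) it is onto $V$, so it is an isometry. Finally, apply Lemma 3.2 to the kernels of two coordinate functions. It shows that every difference $e_x-e_y$ is a root. Hence $\Phi$ is of braid type. $\square$

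## 6. Proof of the theorem

**Classical arrangements are balanced.** Suppose the roots in a plane $L$ admit non-negative weights, not all zero, such that $\sum a_pP_p$ is scalar on $L$. Then for any nonzero $x\in L$, the weighted average of $\cos^2\measuredangle(x,p)$ equals $\frac12$. So the balance condition holds in $L$. In particular, it holds if $L$ contains two orthogonal roots.

In a classical arrangement there are only two other types of planes to consider. Set $m_i=1/w_i$.

The first type contains exactly three roots. After multiplying the $e_i$ by roots of unity, they are the sides of a triangle $e_i,e_j,e_k$ with positive weights. On such a plane,
$$(m_i+m_j)P_{e_i-e_j}+(m_j+m_k)P_{e_j-e_k}+(m_k+m_i)P_{e_k-e_i}=(m_i+m_j+m_k)\operatorname{Id}. \tag{4}$$

The second type is a coordinate plane in the monomial case. There
$$\sum_{\zeta^r=1}(m_i+m_j)P_{e_i-\zeta e_j}=r\,(m_jP_{e_i}+m_iP_{e_j}). \tag{5}$$
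If $w_i=w_j$, this operator is scalar. If $w_j<w_i$, then $e_j$ is a root, and adding a positive multiple of $P_{e_j}$ makes the operator scalar.

**Balanced arrangements are classical.** Let $\Phi$ be irreducible and balanced, with $n\ge10$, or real with $n\ge9$. Then Lemma 3.4 applies to every irreducible flat of dimension at most $6$.

We first construct an elementary set $q_1,\dots,q_4$. Start with any root $q_1$ and the flat $F_1=q_1$. Suppose that $j\le3$ and that an elementary set $q_1,\dots,q_j$ lies in an irreducible flat $F_j$ of dimension at most $2j-1$. Lemma 3.4, applied to $F_j$, gives a root $q_{j+1}$, and the set $q_1,\dots,q_{j+1}$ is elementary. By Lemma 3.2 there is a root $p$ linked to both $F_j$ and $q_{j+1}$. The flat $F_{j+1}=F_j+q_{j+1}+p$ is irreducible and has dimension at most $2j+1$.

*Case 1: no root is linked to three of $q_1,\dots,q_4$.*

Choose a root $p$ linked to $q_1$ and $q_2$. It is orthogonal to $q_3$ and $q_4$. So the component of $q_1$ among the roots orthogonal to $q_3,q_4$ contains $q_2$. Proposition 5.1 applies with $(q_0,q,q')=(q_1,q_3,q_4)$.

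*Case 2: some root $p$ is linked to three of them, say to $q_1,q_2,q_3$.*

By Lemma 4.1, $p\perp q_4$. The flat $G=q_1+q_2+q_3+p$ is irreducible. Choose a root $p'$ linked to $G$ and $q_4$. The flat $F=G+q_4+p'$ is irreducible and has dimension at most $6$. Lemma 3.4 gives a root $q_5\perp F$ such that $q_1,\dots,q_5$ is elementary.

We claim that no root $u$ is linked to all of $q_1,q_4,q_5$. By Lemma 4.1, such a root would be orthogonal to $q_2$ and $q_3$. If $p\perp u$, move $p$ along $q_1$. The new root is linked to $u$, and it is still linked to $q_2,q_3$ and orthogonal to $q_4,q_5$. So in either case we obtain a root with these properties that is linked to $u$. The third root of this root and $u$ is linked to all of $q_2,q_3,q_4,q_5$. This contradicts Lemma 4.1 and proves the claim.

The component of $q_1$ among the roots orthogonal to $q_4,q_5$ contains $p$. So Proposition 5.1 applies with $(q_0,q,q')=(q_1,q_4,q_5)$. $\square$

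## 7. Proofs of the corollaries

*Proof of Corollary 1.2.* Part (a) follows from the theorem and the necessity of the balance condition [PP1].

For (b), use the coordinates $z_i=w_ix_i$. An arrangement of braid type becomes the usual braid arrangement, which is of fiber type and hence free and aspherical.

An arrangement of monomial type becomes the union of the hyperplanes $z_i=\zeta z_j$ and of the hyperplanes $z_i=0$ for $i\in J$. This is a restriction of the reflection arrangement of $G(r,r,n+|J|)$: identify each additional coordinate with a different $z_i$, $i\in J$. It is free by [OT, Section 6.4]. Its complement is aspherical by [ADR], where this is proved for all restrictions of monomial reflection arrangements. $\square$

*Proof of Corollary 1.3.* Let $L$ be a plane spanned by roots. If $L$ contains exactly two roots, the Dunkl condition says that they are orthogonal. If it contains at least three, then two of them are linked, and an operator on $L$ commuting with both projections is scalar. So a Dunkl system with positive weights is balanced, and Theorem 1.1 applies.

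In a plane with exactly three roots, the weights making $\sum a_pP_p$ scalar are unique up to a common factor. If two of the three roots are orthogonal, the third weight is zero. This excludes $w_i=0$.

The triangles connect all the roots $e_i-\zeta e_j$, so (4) gives the first formula with a single constant $\lambda$. Put $a_{e_i}=0$ for $i\notin J$. Then (5) shows that $a_{e_i}-\lambda rm_i$ does not depend on $i$, which is the second formula. $\square$

**The quadratic form.** Let $\mathcal H$ be an arrangement in $\mathbb{CP}^{n-1}$ with weights $a_H>0$, and let $s=\sum a_H$. The weights are *stable* if
$$\sum_{H\supset K}a_H<\frac{\operatorname{codim}K}{n}\,s$$
for every non-empty proper subspace $K$.

Let $K$ now run over the subspaces of codimension two that lie in at least three hyperplanes. Put $a_K=\frac12\sum_{H\supset K}a_H$, let $b_H+1$ be the number of such $K$ contained in $H$, and define
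$$Q(a)=2\sum_Ka_K^2-\sum_Hb_Ha_H^2-\frac{s^2}{n}.$$

We use two results of de Borbon and Panov.

* If $\mathcal H$ is the singular locus of a polyhedral Kähler metric with cone angles $2\pi(1-a_H)\in(0,2\pi)$, then the weights $a_H$ are stable and $Q(a)=0$ [BP1].
* If the weights are stable and $Q(a)=0$, then they form a Dunkl system for some Hermitian form [BP2].

We recall the argument for the second result. By the Kempf–Ness theorem, stability provides a Hermitian form for which $\sum a_HP_H=\frac sn\operatorname{Id}$, where $P_H$ is the projection to the normal of $H$. Let $P_K$ be the projection to the normal plane of $K$. Expanding the squares gives
$$-Q(a)=\sum_K\Big\|\sum_{H\supset K}a_HP_H-a_KP_K\Big\|^2+2\sum_{\{H,H'\}}a_Ha_{H'}\operatorname{tr}(P_HP_{H'}).$$
Here the norm is the Hilbert–Schmidt norm, and the last sum runs over the pairs whose intersection lies in no third hyperplane. If $Q(a)=0$, all the terms vanish, and this is the Dunkl condition.

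*Proof of Corollary 1.4.* An arrangement with stable weights is irreducible. So (a) follows from the two results above and Corollary 1.3.

For (b), let $t_H$ be the number of subspaces of codimension two along which $H$ meets the other hyperplanes. Counting incidences, for $a_H\equiv1$ we get
$$Q(a)=\frac12\sum_H(N+1-t_H)-\frac{N^2}{n}.$$
By Hirzebruch's property this is zero. Hence $\mathcal H$ is classical.

In the braid case there is nothing more to prove. In the monomial case, the hyperplane $H=\{z_i=z_j\}$ has
$$t_H=r\binom{n-1}{2}+1+\big|J\setminus\{i,j\}\big| .$$
This number must not depend on $i$ and $j$. So $J$ is either empty or all of $\{1,\dots,n\}$, and $\mathcal H$ is the reflection arrangement of $G(r,r,n)$ or of $G(r,1,n)$. $\square$

## References

[ADR] N. Amend, P. Deligne, G. Röhrle, *On the $K(\pi,1)$-problem for restrictions of complex reflection arrangements*, Compos. Math. 156 (2020).

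[BP1] M. de Borbon, D. Panov, *Polyhedral Kähler metrics on $\mathbb{CP}^n$*, preprint (2025).

[BP2] M. de Borbon, D. Panov, *The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections*, arXiv:2601.15430.

[BPV] M. de Borbon, D. Panov, A. P. Veselov, *Euclidean $\vee$-systems and real PK arrangements*, arXiv:2607.04859.

[CH] M. Cuntz, I. Heckenberger, *Finite Weyl groupoids*, J. Reine Angew. Math. 702 (2015).

[CHL] W. Couwenberg, G. Heckman, E. Looijenga, *Geometric structures on the complement of a projective arrangement*, Publ. Math. IHÉS 101 (2005).

[CV] O. A. Chalykh, A. P. Veselov, *Locus configurations and $\vee$-systems*, Phys. Lett. A 285 (2001).

[FV] M. V. Feigin, A. P. Veselov, *$\vee$-systems, holonomy Lie algebras, and logarithmic vector fields*, Int. Math. Res. Not. (2018).

[GK] J. Geelen, M. E. Kroeker, *A Sylvester–Gallai-type theorem for complex-representable matroids*, Discrete Comput. Geom.

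[K] L. M. Kelly, *A resolution of the Sylvester–Gallai problem of J.-P. Serre*, Discrete Comput. Geom. 1 (1986).

[KK] J. Kahn, J. P. S. Kung, *Varieties of combinatorial geometries*, Trans. Amer. Math. Soc. 271 (1982).

[OT] P. Orlik, H. Terao, *Arrangements of hyperplanes*, Springer, 1992.

[P] D. Panov, *Real line arrangements with the Hirzebruch property*, Geom. Topol. 22 (2018).

[PP1] D. Panov, A. Petrunin, *Ramification conjecture and Hirzebruch's property of line arrangements*, Compos. Math. 152 (2016).

[PP2] D. Panov, A. Petrunin, *Braid spaces have no geodesic loops*, arXiv:2610.27437.

[V] A. P. Veselov, *Deformations of the root systems and new solutions to generalised WDVV equations*, Phys. Lett. A 261 (1999).
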